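\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\advance\hoffset-20mm \advance\textwidth40mm

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\sloppy
\title[On nilpotent and solvable groups of automorphisms]
{On nilpotent and solvable groups \\ of automorphisms of algebraic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mathbb K$ be a field of characteristic zero and $\Aut\mathbb A^n$ the group of polynomial automorphisms of the affine $n$-space over $\mathbb K$. We prove that every solvable subgroup of $\Aut\mathbb A^n$ has derived length at most $2n+3\log_2n+5$. This answers a question of Furter and Poloni, and the linear order of growth is best possible. For nilpotent subgroups we obtain the sharp bound $n$. The subgroups are not assumed to be connected, and they are not replaced by subgroups of finite index. Similar bounds hold for every smooth variety of nonzero Euler characteristic. If $\mathbb K$ is finitely generated, then the derived length is bounded for the solvable groups of automorphisms of any given variety over $\mathbb K$.
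\end{abstract}
\maketitle

\section*{Introduction}

Let $\mathbb K$ be a field of characteristic zero, $X$ an algebraic variety of dimension $n$ over $\mathbb K$ and $\Aut X$ its group of $\mathbb K$-automorphisms. The basic example is the affine space $X=\mathbb A^n$, whose automorphisms are the maps
$$(x_1,\ldots,x_n)\mapsto(f_1,\ldots,f_n),\qquad f_i\in\mathbb K[x_1,\ldots,x_n],$$
with a polynomial inverse. For $n\geq2$ this group is infinite dimensional, and one would like to know which properties of $\GL_n(\mathbb K)$ it retains. For a group $\Gamma$ denote by $\psi(\Gamma)$ the supremum of the derived lengths of its solvable subgroups. A classical theorem of Zassenhaus \cite{Zas} says that $\psi(\GL_n(\mathbb K))$ is finite. Furter and Poloni \cite[Section 3]{FP} asked whether $\psi(\Aut\mathbb A^n_{\mathbb C})$ is finite, and showed that it equals $5$ for $n=2$. The same value was recently found for the plane Cremona group \cite{FH}. These results rest on actions on a tree and on a hyperbolic space which are particular to dimension two.

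For $n\geq3$ bounds have been obtained in three situations. Solvable groups fixing a smooth point have bounded derived length by the work of Martelo and Rib\'on \cite{MR} (see also \cite{Rib}). Connected solvable groups of birational transformations have derived length at most $2n$ \cite{RUS}, and connected solvable subgroups of $\Aut X$ at most $n+1$ \cite{CKRS}; this settles the question of Furter and Poloni for connected groups. Finally, there are bounds up to finite index. Abboud \cite{Abb} proved that a finitely generated nilpotent subgroup of $\Aut X$ has a subgroup of finite index with derived length at most $n$. Golota \cite{Gol} extended this to birational transformations and obtained the bound $n+1$ for polycyclic groups. The index in these statements is not controlled, and knowledge of the finite subgroups does not make up for this: there are torsion-free virtually abelian groups of arbitrarily large derived length (Remark \ref{flat}). As far as we know, the question was open even for such groups.

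We answer it in general. Let $X$ be smooth with Euler characteristic $\chi\neq0$. Then every solvable subgroup of $\Aut X$ has derived length at most
$$2n+3\log_2(n|\chi|)+5$$
(Theorem \ref{solvable}), and every nilpotent subgroup at most $\max\{n,\,1+\log_2(n|\chi|)\}$ (Theorem \ref{nilpotent}). In particular,
$$n+3\leq\psi(\Aut\mathbb A^n_{\mathbb C})\leq2n+3\log_2n+5\qquad(n\geq2),$$
and the largest derived length of a nilpotent subgroup of $\Aut\mathbb A^n_{\mathbb C}$ is exactly $n$. It follows that locally solvable subgroups are solvable and that every solvable subgroup lies in a maximal one. Over a finitely generated field, $\psi(\Aut X)$ is finite with no condition on $\chi$ (Theorem \ref{fgfield}).

The starting point is the paper \cite{MP} of Makedonskyi and Petravchuk, who bound the derived length of a solvable Lie algebra of derivations by twice its rank over the field of fractions. They build a series of ideals in which an abelian step alternates with a saturation step, and the factor added by saturation acts faithfully on a space of small dimension. We use their theorem to deal with a subgroup of finite index, and a series of normal subgroups resembling their series to deal with the rest. In this analogy saturation means adjoining a finite normal subgroup, and the space of small dimension is a sum of tangent spaces at points over a finite field. This space serves only one Sylow subgroup, so a different finite field is needed for each prime. The main new step is Proposition \ref{main}, which combines the information from all primes. The passage from automorphisms to derivations is the $p$-adic method of \cite{BL}, \cite{Bell}, \cite{Poo}, \cite{CX}, applied as in \cite{Abb}. Counting points modulo a prime is a well-known way to find fixed points of finite groups of prime power order, see \cite{Ser1}.

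A variety is a geometrically integral separated scheme of finite type over $\mathbb K$, of dimension $n\geq1$. By $\chi(X)$ we mean the Euler characteristic of the $\ell$-adic cohomology with compact supports of $X$ over $\overline{\mathbb K}$. It does not depend on $\ell$, and for $\mathbb K=\mathbb C$ it is the topological Euler characteristic. The letters $p$ and $\ell$ denote primes. We write $G^{(i)}$ for the terms of the derived series of a group $G$, $s(G)$ for its derived length and $Z(G)$ for its center. Commutators are $[g,h]=g^{-1}h^{-1}gh$ and $[g_1,\ldots,g_r]=[[g_1,\ldots,g_{r-1}],g_r]$. The inequality $s(G)\leq d$ holds as soon as it holds for all finitely generated subgroups of $G$.

\section{Rigid subgroups of finite index in groups of automorphisms}

\begin{definition*}
A normal subgroup $M$ of a group $H$ is {\it rigid in $H$} if the following holds for all $c_0,\ldots,c_r\in H$ and $g_1,\ldots,g_r\in M$: if the equality
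\begin{equation}\label{word}
c_0\,g_1^t\,c_1\,g_2^t\cdots g_r^t\,c_r=1
\end{equation}
is true for infinitely many integers $t$, then it is true for all integers $t$.
\end{definition*}

The equality $g^t=1$ shows that a rigid subgroup is torsion-free. A normal subgroup of $H$ which is contained in a rigid one is rigid.

The next statement is \cite[Corollary 1 and Theorem 2]{MP}. For earlier bounds of this kind on Lie algebras of vector fields see \cite{ET}, \cite{MR}.

\begin{lemma}\label{lie}
Let $\mathcal O$ be an integral domain which is an algebra over a field of characteristic zero, $R$ its field of fractions and $L$ a Lie subalgebra of $\Der\mathcal O$ with $\dim_RRL\leq n$. If $L$ is solvable, its derived length is at most $2n$. If $L$ is nilpotent, its derived length is at most $n$.
\end{lemma}

Let $k$ be a finite field of odd characteristic $p$ and $W=W(k)$ the ring of integers of the unramified extension of $\mathbb Q_p$ with residue field $k$. Denote by $\mathcal B$ the $p$-adic completion of $W[y_1,\ldots,y_n]$ and by $\mathcal B^r$ the direct product of $r$ copies of $\mathcal B$.

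\begin{lemma}\label{analytic}
Let $\Gamma$ be the group of automorphisms of the $W$-algebra $\mathcal B^r$ and $\Gamma_1$ the kernel of its action on $\mathcal B^r/p\mathcal B^r$. Then:

{\rm 1.} $\Gamma_1$ is rigid in $\Gamma$.

{\rm 2.} Solvable subgroups of $\Gamma_1$ have derived length at most $2n$, and nilpotent ones at most $n$.
\end{lemma}

\begin{proof}
The ring $\mathcal E$ of $W$-linear operators on $\mathcal B^r$ is $p$-adically complete and has no $p$-torsion, and $\Gamma_1\subseteq1+p\mathcal E$. As $p$ is odd, $\log$ and $\exp$ are mutually inverse bijections between $1+p\mathcal E$ and $p\mathcal E$, and the Campbell--Hausdorff formula holds on $p\mathcal E$ \cite[Chapter II, \S8]{Bou}. For $g\in\Gamma_1$ and $t\in\mathbb Z$ we have
\begin{equation}\label{flow}
g^t=\sum_{j\geq0}\frac{(\log g)^j}{j!}\,t^j,
\end{equation}
where the coefficients lie in $\mathcal E$ and tend to zero.

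1. By (\ref{flow}), the left side of (\ref{word}) is a power series $f(t)$ whose coefficients lie in $\mathcal E$ and tend to zero. Fix $b\in\mathcal B^r$. The coefficient of a given monomial in a given component of $f(t)(b)-b$ is a power series in $t$ over $W$ with coefficients tending to zero. By Strassmann's theorem it vanishes identically if it has infinitely many zeros in $\mathbb Z$.

2. Elements of $\Gamma_1$ fix the primitive idempotents of $\mathcal B^r$, so we may assume $r=1$. For $g,h\in\Gamma_1$ formula (\ref{flow}) gives
\begin{equation}\label{limits}
\log g=\lim_{j\to\infty}p^{-j}(g^{p^j}-1),\qquad
[\log g,\log h]=\lim_{j\to\infty}p^{-2j}\log[g^{p^j},h^{p^j}].
\end{equation}
The first equality shows that $\log g$ is a derivation of $\mathcal B$. For a subgroup $U$ of $\Gamma_1$ let $L(U)$ be the closure of the $\mathbb Q_p$-span of $\log U$ in $\mathcal E[1/p]$. The second equality shows that $[L(U),L(V)]\subseteq L([U,V])$ for any subgroups $U,V$. Hence $L=L(U)$ is a Lie algebra over $\mathbb Q_p$, and it is solvable or nilpotent whenever $U$ is. Each $D\in L$ is a continuous $W$-linear derivation of $\mathcal B[1/p]$, so $D=\sum D(y_i)\,\partial/\partial y_i$. By Lemma \ref{lie} we get $L^{(d)}=0$, with $d=2n$ in the solvable case and $d=n$ in the nilpotent case.

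Let $L_i$ be the closure of $L^{(i)}$ and $U_i=\{g\in U\mid\log g\in L_i\}$. Since $[L_i,L_i]\subseteq L_{i+1}$, the Campbell--Hausdorff formula gives $\log(gh)\in\log g+\log h+L_{i+1}$ for $g,h\in U_i$. Thus $U_i$ is a subgroup, and $\log$ induces a homomorphism from $U_i$ to the additive group $L_i/L_{i+1}$ with kernel $U_{i+1}$. As $U_0=U$ and $U_d=1$, we obtain $s(U)\leq d$.
\end{proof}

\begin{lemma}\label{discs}
Let $\mathcal X$ be an integral separated scheme, smooth of relative dimension $n$ over $W$. Let $H$ be a group of $W$-automorphisms of $\mathcal X$ which preserves a set $\Omega\subseteq\mathcal X(k)$ of $r\geq1$ points. Then $H$ has a rigid subgroup $M$ of finite index such that:

{\rm 1.} For $\ell\neq p$ every $\ell$-subgroup of $H/M$ embeds in $\GL_{nr}(k)$.

{\rm 2.} Solvable subgroups of $M$ have derived length at most $2n$, and nilpotent ones at most $n$.
\end{lemma}

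\begin{proof}
For each $a\in\Omega$ identify the completed local ring of $\mathcal X$ at $a$ with $W[[x_1,\ldots,x_n]]$, and embed it in a copy of $\mathcal B$ by $x_i\mapsto py_i$. An element $h\in H$ induces an isomorphism from the completed local ring at $a$ to the one at $h(a)$, namely the pull-back by $h^{-1}$. It is a substitution $x\mapsto\varphi(x)$ with $\varphi(0)\in pW^n$. It extends in a unique way to a homomorphism of $W$-algebras $\mathcal B\to\mathcal B$, given by
\begin{equation}\label{rescale}
y\mapsto p^{-1}\varphi(py)\equiv p^{-1}\varphi(0)+\varphi'(0)y\pmod p.
\end{equation}
By uniqueness these extensions are compatible with composition, so they define a homomorphism $H\to\Gamma$. It is injective, because an automorphism of an integral separated scheme which acts trivially on a local ring is the identity.

Let $M$ be the preimage of $\Gamma_1$. By Lemma \ref{analytic} it is rigid in $H$ and satisfies part 2. By (\ref{rescale}) the group $H/M$ embeds in the finite group $\Aff_n(k)\wr S_r$, where $\Aff_n$ is the affine group and $S_r$ the symmetric group. The kernel of the map $\Aff_n(k)\wr S_r\to\GL_n(k)\wr S_r\subseteq\GL_{nr}(k)$ is a $p$-group, and part 1 follows.
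\end{proof}

Let $X$ be a smooth variety and $G$ a finitely generated subgroup of $\Aut X$. There are a finitely generated subring $A\subseteq\mathbb K$ and a smooth separated $A$-scheme $\mathcal X$ of finite type with $\mathcal X_{\mathbb K}=X$, such that the generators of $G$ extend to $A$-automorphisms of $\mathcal X$. Inverting an element of $A$, we can make $A$ smooth over $\mathbb Z$. We call such a pair $(A,\mathcal X)$ a {\it model} for $G$. The ring $A$ can be chosen to contain any given finite subset of $\mathbb K$. A ring homomorphism from $A$ to a finite field $k$ gives a finite set $\mathcal X(k)$ on which $G$ acts. The next statement is a standard form of the embedding lemma of Lech and Cassels.

\begin{lemma}\label{lift}
Let $A$ be an integral domain which is smooth over $\mathbb Z$. Every homomorphism from $A$ to a finite field $k$ lifts to an injective homomorphism $A\to W(k)$.
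\end{lemma}

\begin{proof}
After inverting an element outside the kernel, we may assume that $A$ is \'etale over a polynomial ring $\mathbb Z[t_1,\ldots,t_e]$. Every residue class of $W(k)$ is uncountable, so the images of the $t_i$ in $k$ have lifts to $W(k)$ which are algebraically independent over $\mathbb Q$. By Hensel's lemma the resulting embedding of $\mathbb Z[t_1,\ldots,t_e]$ extends to a homomorphism $A\to W(k)$ lifting the given one. Its kernel meets $\mathbb Z[t_1,\ldots,t_e]$ in zero. Since $A$ is a domain algebraic over this ring, the kernel is zero.
\end{proof}

\begin{lemma}\label{count}
Let $X$ be a smooth variety. Suppose that $\chi(X)\neq0$ or that $\mathbb K$ is finitely generated over $\mathbb Q$. Then there is an integer $\mu=\mu(X)\geq1$ with the following property. For every finitely generated subgroup $G\subseteq\Aut X$ and every prime $\ell$ there are a model $(A,\mathcal X)$ for $G$ and a homomorphism from $A$ to a finite field $k$ of characteristic different from $2$ and $\ell$, such that $\mathcal X(k)\neq\emptyset$ and the largest power of $\ell$ dividing $|\mathcal X(k)|$ is at most $\mu$. If $\chi(X)\neq0$, one can take $\mu=|\chi(X)|$.
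\end{lemma}

\begin{proof}
For $X=\mathbb A^n$ this is clear with $\mu=1$: take $A$ containing $1/(2\ell)$ and note that $|\mathbb A^n(k)|=|k|^n$.

In general, by the theorems of Nagata and Hironaka, $X$ is the complement of a normal crossing divisor in a smooth proper variety. Spread out this compactification together with $X$. We get a model $f\colon\mathcal X_0\to\Spec A_0$ for the trivial group, with geometrically irreducible fibres, such that for every $\ell$ the sheaves $R^if_!\mathbb Q_\ell$ are lisse on $\Spec A_0[1/\ell]$. They correspond to continuous representations of the fundamental group of this scheme, and these preserve $\mathbb Z_\ell$-lattices. For $\nu\geq1$ the alternating sum of their characters, taken modulo $\ell^\nu$, is therefore a class function $\theta$ on a finite quotient $\Pi$ of the fundamental group. We have $\theta(1)\equiv\chi(X)$. The Grothendieck--Lefschetz trace formula \cite{Del} gives
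\begin{equation}\label{trace}
|\mathcal X_0(k)|\equiv\theta(\mathrm{Fr}_k)\pmod{\ell^\nu}
\end{equation}
for every homomorphism from $A_0[1/\ell]$ to a finite field $k$, where $\mathrm{Fr}_k\in\Pi$ is the geometric Frobenius element. Given $G$ and $\ell$, choose a model for $G$ by base change of $\mathcal X_0$ to a ring $A\supseteq A_0[1/(2\ell)]$.

\underline{Case 1.} Let $\chi(X)\neq0$. Choose $\nu$ such that $\ell^\nu$ does not divide $\chi(X)$. Let $k$ be the extension of degree $|\Pi|$ of the residue field of any maximal ideal of $A$. Then $\mathrm{Fr}_k=1$, and (\ref{trace}) shows that $|\mathcal X(k)|$ is nonzero and is divisible by the same powers of $\ell$ as $\chi(X)$.

\underline{Case 2.} Let $\mathbb K$ be finitely generated. We may assume that $\mathbb K$ is the field of fractions of $A_0$ and that $\Spec A$ is open in $\Spec A_0$. By the Lang--Weil estimate there are two closed points of $\Spec A_0$, with residue fields $k_1,k_2$ of different characteristics, such that the numbers $\mu_j=|\mathcal X_0(k_j)|$ are positive. Fix them independently of $G$ and $\ell$, and put $\mu=\max\{\mu_1,\mu_2\}$. Given $\ell$, choose $j$ with $\operatorname{char}k_j\neq\ell$, and $\nu$ such that $\ell^\nu$ does not divide $\mu_j$. By the Chebotarev theorem for schemes of finite type over $\mathbb Z$ \cite[Chapter 9]{Ser2}, the closed points whose Frobenius element is conjugate in $\Pi$ to $\mathrm{Fr}_{k_j}$ are Zariski dense. Let $k$ be the residue field of such a point in $\Spec A$. Then $|\mathcal X(k)|\equiv\mu_j\pmod{\ell^\nu}$ by (\ref{trace}), as required.
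\end{proof}

\begin{definition*}
A finite $\ell$-group is {\it $m$-small} if it is a quotient of a finite $\ell$-subgroup of $\GL_m(k)$ for some field $k$ of characteristic different from $\ell$. An {\it $(\ell,m)$-pair} in a group $G$ is a pair $(H,M)$ of subgroups of finite index such that $|G:H|$ is prime to $\ell$, $M$ is a rigid subgroup of $H$, and the Sylow $\ell$-subgroups of $H/M$ are $m$-small.
\end{definition*}

Subgroups and quotients of $m$-small groups are $m$-small.

\begin{lemma}\label{small}
If $P$ is an $m$-small $\ell$-group, then $s(P)\leq1+\log_2m$. If moreover $P$ is elementary abelian, then $|P|<\ell^{2m}$.
\end{lemma}

\begin{proof}
Over $\overline k$ a finite $\ell$-subgroup of $\GL_m(k)$ is conjugate to a group of monomial matrices. Its diagonal subgroup is abelian with at most $m$ generators. The quotient by this subgroup lies in a Sylow $\ell$-subgroup of $S_m$, which has order at most $\ell^{m-1}$ and derived length at most $\log_\ell m$. Both claims follow.
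\end{proof}

\begin{proposition}\label{pairs}
Let $X$ and $\mu$ be as in Lemma \ref{count}, let $m=n\mu$, and let $G$ be a finitely generated subgroup of $\Aut X$. Then:

{\rm 1.} $G$ has a rigid subgroup $N$ of finite index.

{\rm 2.} For every prime $\ell$ there is an $(\ell,m)$-pair $(H,M)$ in $G$.

{\rm 3.} These can be chosen so that solvable subgroups of $N$ and of $M$ have derived length at most $2n$, and nilpotent ones at most $n$.
\end{proposition}

\begin{proof}
Given $\ell$, take $(A,\mathcal X)$ and $A\to k$ from Lemma \ref{count}, and lift this homomorphism to an embedding $A\to W$ by Lemma \ref{lift}. The scheme $\mathcal X_W$ is smooth and separated over $W$, and its generic fibre comes from that of $\mathcal X$ by a field extension. Hence $\mathcal X_W$ is integral and $G$ acts on it faithfully. Lemma \ref{discs} applied to $G$ and $\Omega=\mathcal X(k)$, for any one prime $\ell$, gives $N$.

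Now let $P$ be a Sylow $\ell$-subgroup of the permutation group induced by $G$ on $\mathcal X(k)$, and let $\Omega$ be a smallest orbit of $P$. The lengths of all $P$-orbits are powers of $\ell$, so $|\Omega|$ divides $|\mathcal X(k)|$ and thus $|\Omega|\leq\mu$. The stabilizer $H$ of the set $\Omega$ in $G$ contains the preimage of $P$, so its index is finite and prime to $\ell$. Lemma \ref{discs} applied to $H$ and $\Omega$ gives $M$.
\end{proof}

\section{Nilpotent subgroups of the group $\Aut X$}

\begin{theorem}\label{nilpotent}
Let $X$ be a smooth variety of dimension $n$ over a field of characteristic zero with $\chi=\chi(X)\neq0$. Then every locally nilpotent subgroup $G$ of $\Aut X$ is solvable, and
$$s(G)\leq\max\{n,\ 1+\log_2(n|\chi|)\}.$$
\end{theorem}

\begin{proof}
We may assume that $G$ is finitely generated and nilpotent. Let $m=n|\chi|$ and let $d$ be the integer part of the stated bound. The group $G$ is residually finite, and its finite quotients are direct products of their Sylow subgroups. So it is enough to show that $P^{(d)}=1$ for every prime $\ell$ and every finite $\ell$-group $P$ which is a quotient of $G$.

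Take an $(\ell,m)$-pair $(H,M)$ with $s(M)\leq n$ from Proposition \ref{pairs}, and let $T$ be the finite torsion subgroup of $H$. The torsion-free nilpotent group $H/T$ contains $MT/T$ as a subgroup of finite index. These two groups have the same Mal'cev completion and hence the same derived length. Therefore $H^{(d)}\subseteq T$. Since $M$ is torsion-free, $H^{(d)}$ maps isomorphically onto $(H/M)^{(d)}$. The group $H/M$ is finite and nilpotent, and its Sylow $\ell$-subgroup has derived length at most $d$ by Lemma \ref{small}. Thus $H^{(d)}$ is finite of order prime to $\ell$.

As $|G:H|$ is prime to $\ell$, the group $H$ maps onto $P$. So $P^{(d)}$ is an image of $H^{(d)}$, and it is trivial.
\end{proof}

\begin{corollary}\label{nilaffine}
Every locally nilpotent subgroup of $\Aut\mathbb A^n$ has derived length at most $n$. For $\mathbb K=\mathbb C$ this bound is attained by a nilpotent subgroup.
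\end{corollary}

\begin{proof}
We have $\chi(\mathbb A^n)=1$ and $1+\log_2n\leq n$. Nilpotent groups of triangular automorphisms with derived length $n$ are given in \cite[Section 6]{Gol}.
\end{proof}

\section{Solvable subgroups of $\Aut X$}

The derived length of a solvable group cannot be read off from its quotients of prime power order, so we have to use all primes at once. We begin with a counterpart for groups of the series of ideals in the proof of \cite[Theorem 2]{MP}.

Let $G$ be a group and $N$ a solvable rigid subgroup of finite index in $G$, with $s(N)=d$. Put $Z_0=N_0=1$ and define for $i=1,\ldots,d$
\begin{gather*}
C_i=\{g\in N\mid[g,N^{(d-i)}]\subseteq N_{i-1}\},\\
Z_i=\{g\in G\mid[g,C_i]\subseteq N_{i-1}\},\qquad N_i=N\cap Z_i.
\end{gather*}
The centralizer of a normal subgroup is normal, so by induction all these are normal subgroups of $G$.

\begin{lemma}\label{roots}
With this notation:

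{\rm 1.} $N_d=N$, and $[Z_i,N_i]\subseteq N_{i-1}$ for $i=1,\ldots,d$.

{\rm 2.} Let $H$ be any subgroup of finite index in $G$ and $M$ a rigid subgroup of $H$. If $h\in M$ and $h^a\in Z_i$ for some $a\geq1$, then $h\in Z_i$.
\end{lemma}

\begin{proof}
1. We have $N^{(d-i)}\subseteq N_i$ for all $i$: this is trivial for $i=0$ and follows from the definition of $C_i$ for $i\geq1$. In particular $N_d=N$. The inclusion $N^{(d-i+1)}\subseteq N_{i-1}$ gives $N^{(d-i)}\subseteq C_i$. Therefore $[N_i,N^{(d-i)}]\subseteq[Z_i,C_i]\subseteq N_{i-1}$, that is, $N_i\subseteq C_i$. Hence $[Z_i,N_i]\subseteq N_{i-1}$.

2. For $g\in G$ and $c\in C_i$ the commutator $[g,c]$ lies in $N$, so it belongs to $N_{i-1}$ if and only if it belongs to $Z_{i-1}$. By induction on $i$ we get
\begin{equation}\label{member}
g\in Z_i\iff[g,c_i,c_{i-1},\ldots,c_1]=1\ \text{ for all }c_1\in C_1,\ldots,c_i\in C_i
\end{equation}
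(for $i=0$ the commutator is $g$ itself). Fix elements $c_j\in C_j$ and choose $e\geq1$ such that all $c_j^e$ lie in $H$. Put
$$w(t,u)=[h^t,c_i^u,\ldots,c_1^u],\qquad t,u\in\mathbb Z.$$
By (\ref{member}), $w(t,u)=1$ whenever $a$ divides $t$. For a fixed $u$ divisible by $e$ this is an equality of the form (\ref{word}) in the group $H$. Since $M$ is rigid in $H$, we obtain $w(1,u)=1$ for all $u$ divisible by $e$. The latter is an equality of the form (\ref{word}) in the group $G$, with variable $u$ and with $c_j\in N$. Since $N$ is rigid in $G$, we obtain $w(1,1)=1$. By (\ref{member}), $h\in Z_i$.
\end{proof}

\begin{lemma}\label{series}
The group $G$ has a series of normal subgroups
$$1=Z_0\subseteq T_0\subseteq Z_1\subseteq T_1\subseteq\cdots\subseteq Z_d\subseteq T_d=G$$
such that:

{\rm 1.} $T_i/N_i$ is finite for $0\leq i\leq d$, and $Z_{i+1}/T_i$ is abelian for $0\leq i<d$.

{\rm 2.} If $H$ has finite index in $G$ and $M$ is rigid in $H$, then $M\cap T_i\subseteq Z_i$ for all $i$.
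\end{lemma}

\begin{proof}
Lemma \ref{roots} with $H=G$ and $M=N$ shows that $N/N_i$ is torsion-free. So the finite normal subgroups of $G/N_i$ have order at most $|G:N|$, and there is a largest one. Call it $T_i/N_i$. Then $T_i\cap N=N_i$, and $T_d=G$ because $N_d=N$.

The group $Z_i/N_i$ embeds in $G/N$, whence $Z_i\subseteq T_i$. Let $i<d$. From $[T_i,C_{i+1}]\subseteq T_i\cap N=N_i$ we get $T_i\subseteq Z_{i+1}$. By part 1 of Lemma \ref{roots}, $N_{i+1}/N_i$ is a central subgroup of finite index in $Z_{i+1}/N_i$. By Schur's theorem \cite[10.1.4]{Rob} the derived subgroup of $Z_{i+1}/N_i$ is finite. It is normal in $G/N_i$ and so lies in $T_i/N_i$. This proves part 1. Every element of $T_i$ has a positive power in $N_i\subseteq Z_i$, so part 2 follows from Lemma \ref{roots}.
\end{proof}

We also need the following consequence of Newman's estimates for solvable linear groups (\cite{New}, see also \cite[\S3]{MW}).

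\begin{lemma}\label{newman}
An irreducible solvable subgroup of $\GL_r(\mathbb F_\ell)$ has derived length at most $2\log_2(2r)$.
\end{lemma}

\begin{proposition}\label{main}
Let $G$ be a solvable group with a rigid subgroup $N$ of finite index, and let $m\geq1$. Suppose that $G$ has an $(\ell,m)$-pair $(H_\ell,M_\ell)$ for every prime $\ell$. Then
$$s(G)\leq s(N)+3\log_2m+5.$$
\end{proposition}

\begin{proof}
Let $d=s(N)$ and take the series of Lemma \ref{series}. Let $c$ be the integer part of $4+2\log_2m$. Put $G^*=G^{(c)}$ and $U^*=U\cap G^*$ for any subgroup $U$ of $G$. If $U$ is normal in $G$, then
\begin{equation}\label{index}
|U:U\cap H_\ell|=|UH_\ell:H_\ell|\quad\text{is prime to }\ell.
\end{equation}
Define normal subgroups $B_i\subseteq Z_i^*$ of $G$ by
$$B_0=1,\qquad B_i/B_{i-1}=Z(Z_i^*/B_{i-1}),\quad i=1,\ldots,d.$$
Clearly $s(B_d)\leq d$. Since $[Z_i^*,N_i^*]\subseteq N_{i-1}^*$ by Lemma \ref{roots}, induction gives $N_i^*\subseteq B_i$. Hence the groups
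$$E_i=T_i^*/B_i,\qquad i=0,\ldots,d,$$
are finite. The group $G$ acts on them by conjugation. We prove the following three assertions by induction on $i$.

\smallskip
$(a_i)$ For every $\ell$ the image of $M_\ell\cap T_i^*$ in $E_i$ has order prime to $\ell$.

$(b_i)$ All Sylow subgroups of $E_i$ are $m$-small.

$(c_i)$ $E_i$ has a series of $G$-invariant subgroups on whose factors $G^*$ acts trivially.
\smallskip

Assertion $(a_0)$ holds because $M_\ell\cap T_0\subseteq Z_0=1$.

\underline{Step 1:} $(a_i)$ implies $(b_i)$. By (\ref{index}) the image of $H_\ell\cap T_i^*$ in $E_i$ contains a Sylow $\ell$-subgroup of $E_i$. By $(a_i)$ this Sylow subgroup maps injectively to the quotient of that image by the image of $M_\ell\cap T_i^*$. This quotient is a homomorphic image of $(H_\ell\cap T_i^*)/(M_\ell\cap T_i^*)$, which embeds in $H_\ell/M_\ell$. So its $\ell$-subgroups are $m$-small.

\underline{Step 2:} $(b_i)$ implies $(c_i)$. Take a maximal series of $G$-invariant subgroups of $E_i$. As $G$ is solvable, each factor is an irreducible $G$-module over some prime field $\mathbb F_\ell$. Its dimension is less than $2m$ by $(b_i)$ and Lemma \ref{small}. By Lemma \ref{newman} the group induced on it by $G$ has derived length at most $2\log_2(4m)$, hence at most $c$. So $G^*$ acts trivially on the factor.

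\underline{Step 3:} $(a_i)$ and $(c_i)$ imply $(a_{i+1})$ for $i<d$. Consider the group $Q=Z_{i+1}^*/B_i$ and write $\bar g$ for the image in $Q$ of an element $g\in Z_{i+1}^*$. The group $Q$ contains $E_i$, and $Q/E_i$ is abelian by Lemma \ref{series}. Together with $(c_i)$ this shows that $Q$ is nilpotent. The quotient $Q/Z(Q)=Z_{i+1}^*/B_{i+1}$ is a subgroup of $E_{i+1}$, so it is finite.

For a prime $q$ let $Q_q$ be the preimage in $Q$ of the unique Sylow $q$-subgroup of $Q/Z(Q)$. These subgroups generate $Q$. If $q\neq\ell$, then $[Q_\ell,Q_q]\subseteq Z(Q)$. The commutator thus defines a bimultiplicative map on the product of $Q_\ell/Z(Q)$ and $Q_q/Z(Q)$. These groups have coprime orders, so
\begin{equation}\label{coprime}
[Q_\ell,Q_q]=1\qquad(q\neq\ell).
\end{equation}
Moreover, $[Q_\ell,Q_\ell]$ is an $\ell$-group, because by Schur's theorem its exponent divides the index of the center of $Q_\ell$.

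Let $h\in M_\ell\cap T_{i+1}^*$ be an element whose image in $E_{i+1}$ has order a power of $\ell$. We must show that this image is trivial. By part 2 of Lemma \ref{series} we have $h\in Z_{i+1}^*$, and so $\bar h\in Q_\ell$. By (\ref{index}) the image of $H_\ell\cap Z_{i+1}^*$ in $Q/Z(Q)$ contains the Sylow $\ell$-subgroup. Hence every element of $Q_\ell$ has the form $\bar gz$, where $g\in H_\ell\cap Z_{i+1}^*$, $\bar g\in Q_\ell$ and $z\in Z(Q)$. For such $g$ we have
$$[h,g]\in M_\ell\cap T_i^*,$$
since $M_\ell$ is normal in $H_\ell$ and $Z_{i+1}/T_i$ is abelian. By $(a_i)$ the order of $[\bar h,\bar g]$ is prime to $\ell$. But this element lies in the $\ell$-group $[Q_\ell,Q_\ell]$, so it is trivial. Thus $\bar h$ centralizes $Q_\ell$, and by (\ref{coprime}) it is central in $Q$. This means that $h\in B_{i+1}$, and $(a_{i+1})$ is proved.

The induction is complete. The group $E_d=G^*/B_d$ is nilpotent by $(c_d)$, so $s(E_d)\leq1+\log_2m$ by $(b_d)$ and Lemma \ref{small}. Therefore
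$$s(G)\leq c+s(E_d)+s(B_d)\leq(4+2\log_2m)+(1+\log_2m)+d,$$
which is the required bound.
\end{proof}

\begin{theorem}\label{solvable}
Let $X$ be a smooth variety of dimension $n$ over a field of characteristic zero with $\chi=\chi(X)\neq0$. Then every locally solvable subgroup $G$ of $\Aut X$ is solvable, and
$$s(G)\leq2n+3\log_2(n|\chi|)+5.$$
If $G$ is polycyclic, then $s(G)\leq n+3\log_2(n|\chi|)+6$.
\end{theorem}

\begin{proof}
We may assume that $G$ is finitely generated and solvable. By Proposition \ref{pairs} the hypotheses of Proposition \ref{main} hold with $m=n|\chi|$ and $s(N)\leq2n$. This gives the first bound.

Let $G$ be polycyclic. By Mal'cev's theorem (see \cite[Section 15.1]{Rob}) it has a normal subgroup of finite index whose derived subgroup is nilpotent. Replace $N$ by its intersection with this subgroup. Then $N$ is still rigid, and $s([N,N])\leq n$ by part 3 of Proposition \ref{pairs}. So $s(N)\leq n+1$, and Proposition \ref{main} gives the second bound.
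\end{proof}

\begin{theorem}\label{fgfield}
Let $\mathbb K$ be finitely generated over $\mathbb Q$ and let $X$ be any variety over $\mathbb K$. Then $\psi(\Aut X)$ is finite.
\end{theorem}

\begin{proof}
The group $\Aut X$ acts faithfully on the smooth locus of $X$, so we may assume that $X$ is smooth. Propositions \ref{pairs} and \ref{main} give the bound $2n+3\log_2(n\mu(X))+5$ for all finitely generated solvable subgroups, and hence for all solvable subgroups.
\end{proof}

\begin{corollary}
Let $X$ be as in Theorem \ref{solvable} or Theorem \ref{fgfield}, and let $\Gamma$ be any subgroup of $\Aut X$. Then every solvable subgroup of $\Gamma$ lies in a maximal solvable subgroup of $\Gamma$, and $\Gamma$ has a largest solvable normal subgroup.
\end{corollary}

\begin{proof}
Since $\psi(\Aut X)$ is finite, locally solvable subgroups of $\Gamma$ are solvable. This applies to the union of a chain of solvable subgroups, so Zorn's lemma gives the first claim. It also applies to the product of all solvable normal subgroups, which gives the second.
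\end{proof}

The next example, which follows the usual construction of triangular groups, provides a lower bound.

\begin{example}\label{lower}
Let $G\subseteq\Aut\mathbb A^n$ be solvable with $s(G)=d\geq1$ and let $V=\mathbb K[x_1,\ldots,x_n]$. The automorphisms $(x,z)\mapsto(g(x),z+v(x))$ of $\mathbb A^{n+1}$, with $g\in G$ and $v\in V$, form a group $\widetilde G=G\ltimes V$. Take $g\neq1$ in $G^{(d-1)}$. By induction $(g-1)^jV\subseteq\widetilde G^{(j)}$ for $j\leq d$. Distinct powers of $g$ are linearly independent operators on $V$ by Dedekind's lemma, and the group algebra of a cyclic group over $\mathbb K$ has no nonzero nilpotent elements. So $(g-1)^dV\neq0$, and $s(\widetilde G)=d+1$.
\end{example}

\begin{corollary}\label{answer}
For all $n\geq2$ we have
$$n+3\leq\psi(\Aut\mathbb A^n_{\mathbb C})\leq2n+3\log_2n+5.$$
The largest derived length of a polycyclic subgroup of $\Aut\mathbb A^n_{\mathbb C}$ lies between $n+1$ and $n+3\log_2n+6$.
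\end{corollary}

\begin{proof}
The upper bounds are Theorem \ref{solvable} with $\chi=1$. The first lower bound follows from Example \ref{lower} and the equality $\psi(\Aut\mathbb A^2_{\mathbb C})=5$ of \cite{FP}. Polycyclic subgroups of derived length $n+1$ are constructed in \cite[Section 6]{Gol}.
\end{proof}

\begin{remark}\label{flat}
Write a finite solvable group as $F/R$, where $F$ is free of finite rank. It is well known that $F/[R,R]$ is torsion-free. This group contains the free abelian group $R/[R,R]$ with finite index, and its derived length is at least $s(F/R)$. Thus it has no nontrivial finite subgroups, and a subgroup of finite index acts faithfully on $\mathbb A^1_{\mathbb C}$ by translations. By Theorem \ref{solvable} the whole group has no faithful action on $\mathbb A^n_{\mathbb C}$ once $s(F/R)>n+3\log_2n+6$.
\end{remark}

\begin{remark}
The bounds in Theorems \ref{nilpotent} and \ref{solvable} cannot be made independent of $\chi$, since every finite group acts faithfully on some smooth complex projective curve of genus at least two. Our argument does not determine the exact value of $\psi(\Aut\mathbb A^n_{\mathbb C})$ for $n\geq3$. It also does not apply to complex varieties with $\chi=0$ or to groups of birational transformations, for which we have no substitute for the small orbits used in Proposition \ref{pairs}.
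\end{remark}

\end{document}
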